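\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{refthm}{Theorem}
\renewcommand{\therefthm}{\Alph{refthm}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\spn}{span}

\title{Continuous Solutions of Partial Differential Equations\\ with Constant Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether the constant coefficient equation $P(D)u=f$ on $\R^n$ must have a continuous solution when $f$ is H\"older continuous and $P$ is an arbitrary nonzero polynomial. We show that the answer is yes exactly when $n\le4$. In these dimensions a solution can be found in every H\"older class below that of $f$, although convolution with a fundamental solution need not produce one. For $n\le3$ it is enough that $f$ be continuous. For $n\ge5$ we give a second order equation with H\"older continuous data and no bounded local solution.
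\end{abstract}
2020 Mathematics Subject Classification. 35E20; 35E05; 42B15.

\section{Introduction}
\subsection{Solvability in spaces of continuous functions}
Let $P\neq0$ be a polynomial on $\R^n$ with complex coefficients, and let $D=-i\nabla$. The general existence theory for $P(D)u=f$ begins with the theorem of Malgrange \cite{M} and Ehrenpreis \cite{E} that $P(D)$ has a fundamental solution. On the $L^2$ scale no regularity is lost.

\begin{refthm}[\cite{M,H55}; see {\cite[Chapter X]{H}}]\label{thmA}
There is a fundamental solution $E$ of $P(D)$ such that $E*f\in H^s_{loc}(\R^n)$ for every $s\in\R$ and every compactly supported $f\in H^s(\R^n)$.
\end{refthm}

Theorem \ref{thmA} and the Sobolev embedding give a continuous solution if $f$ has more than $n/2$ derivatives. Much less is known outside the $L^2$ scale, unless $P$ is elliptic, parabolic, or of some other special type. Littman \cite{L} showed that the $L^2$ estimates for the wave operator do not carry over to $L^p$ in general. Kenig and Tomas \cite{KT} found second order polynomials whose reciprocals are bounded but are not $L^p$ multipliers for any $p\ne2$. Continuous solutions are known to exist for certain underdetermined elliptic systems, such as the divergence equation; see \cite{BB,MP}.

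The direct way to obtain continuous solutions is to find a locally integrable fundamental solution. M.~Riesz asked for one in the case of hypoelliptic operators, and H\"ormander returned to this question in 1999.

\begin{refthm}[\cite{H99}]\label{thmB}
The fundamental solutions of a hypoelliptic operator $P(D)$ of positive order are locally integrable when $n=2$. For every $n\ge14$ there is a hypoelliptic operator for which this fails.
\end{refthm}

For general $P$ this route is closed in much lower dimensions. For instance, the Schr\"odinger kernel in $3+1$ variables has modulus $c|t|^{-3/2}$. However, a solution does not have to be given by a convolution, so the following question remains.

\begin{description}
\item[Question] For which $n$ does every equation $P(D)u=f$ on $\R^n$, with $P\ne0$ and $f$ H\"older continuous, have a continuous solution?
\end{description}

\subsection{Results and outline}
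Our first two theorems answer the question in every dimension. Equations are understood in the sense of distributions.

\begin{theorem}\label{holder}
Let $n\le4$, $P\ne0$ and $0<\alpha<1$. For every $f\in C^\alpha_{loc}(\R^n)$ there is a solution of $P(D)u=f$ on $\R^n$ which belongs to $C^\beta_{loc}(\R^n)$ for all $\beta<\alpha$.
\end{theorem}

\begin{theorem}\label{counter}
Let $n\ge5$ and $0<\alpha<\min(1,\frac{n-4}4)$. Write points of $\R^n$ as $(t,s,x)\in\R\times\R\times\R^{n-2}$. There is an $f\in C^\alpha(\R^n)$ such that
\[
(\partial_t+i\partial_s+i\Delta_x)u=f
\]
has no bounded solution in any neighborhood of the origin.
\end{theorem}

In three variables the H\"older condition can be dropped. We call $P(\xi)$ and $cP(L\xi+\zeta)$ \emph{equivalent} when $c\ne0$, $L\in GL_n(\R)$ and $\zeta\in\C^n$. The two operators differ by a constant factor, a linear change of variables and conjugation with an exponential.

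\begin{theorem}\label{three}
Let $n\le3$ and $P\ne0$. For every $f\in C(\R^n)$ the equation $P(D)u=f$ has a solution $u\in C(\R^n)$. Moreover, unless $n=3$ and $P$ is equivalent to one of
\begin{equation}\label{except}
\xi_3+\xi_1^2+\xi_2^2,\qquad \xi_3+\xi_1\xi_2,\qquad \xi_3+\xi_1\xi_2+\xi_1^3,
\end{equation}
there is a fundamental solution which is a locally finite measure. This measure is a locally integrable function if $P$ is not constant along any real direction.
\end{theorem}

The polynomials \eqref{except} are not hypoelliptic, so the positive part of Theorem \ref{thmB} extends to $n=3$ as a by-product.

\begin{remark}
Two comments on the scope of Theorem \ref{holder}.
\begin{itemize}
\item No choice of fundamental solution $E$ proves it. Take $P(D)=i\partial_t+\Delta_x$ with $x\in\R^3$. Let $u_N=\chi(t,x)e^{it\Delta}[g(N\cdot)]$, where $\chi$ is a cutoff equal to $1$ near $0$ and $\widehat g\ge0$ is a bump on an annulus. Then $u_N(0)=g(0)\neq0$. Away from the origin the free wave is $O(N^{-3/2})$; an $x$-derivative costs $N$ and a $t$-derivative costs $N^2$. Thus $\|P(D)u_N\|_{C^\alpha}\lesssim N^{2\alpha-1/2}$. Since $u_N=E*P(D)u_N$, the closed graph theorem shows that convolution with $E$ does not map $C^\alpha_c$ into $L^\infty_{loc}$ for $\alpha<\frac14$.
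\item We do not decide whether one can take $\beta=\alpha$ when $n=4$, or whether continuity of $f$ suffices there.
\end{itemize}
\end{remark}

Theorem \ref{holder} follows by duality from an $L^1$ inequality. For $\phi\in C_c^\infty(\R^n)$ put $\phi_j(x)=2^{jn}\phi(2^jx)$.

\begin{theorem}\label{main}
Let $n\le4$, $P\ne0$, $\varepsilon>0$, and let $X\subset\R^n$ be an open ball. Then
\begin{equation}\label{apriori}
\|\phi_j*u\|_{L^1}\lesssim 2^{j\varepsilon}\|P(D)u\|_{L^1},\qquad u\in C_c^\infty(X),\quad j\ge1,
\end{equation}
uniformly for $\phi$ in bounded subsets of $C_c^\infty(\R^n)$.
\end{theorem}

Because of the uniformity in $\phi$, the validity of \eqref{apriori} depends only on the equivalence class of $P$.

To prove Theorem \ref{main} we study the space spanned by the derivatives of $P$. Usually these derivatives are simultaneously small only on a thin set, and then H\"ormander's fundamental solution gives \eqref{apriori}. The remaining polynomials form a short list of dispersive operators. For those we use the compact support of $u$, which allows us to recover $u$ from $P(D)u$ both forward and backward in time.

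Section \ref{Pre} contains the definitions and the two analytic tools. Section \ref{Class} gives the classification in four variables. Theorems \ref{main} and \ref{holder} are proved in Section \ref{Mainproof}, and Theorem \ref{three} in Section \ref{Three}. The counterexample is in Section \ref{Five}.

\section{Definitions and preliminary estimates}\label{Pre}
\subsection{Notations}
We write $\lan s\ran=1+|s|$. The parameter $T$ is at least $2$. Implicit constants may depend on $P$, $X$ and $\varepsilon$, but not on $T$, $j$ or $u$.

A \emph{module} is a finite dimensional real vector space of real polynomials which contains the constants and is closed under differentiation. Its number of variables $k(V)$ is the codimension of $\{\eta\in\R^n:\partial_\eta V=0\}$. We write $\nabla q\subset V$ if all first derivatives of $q$ lie in $V$. Let $\Omega_T(V)$ be the set on which all elements of a fixed basis of $V$ have modulus at most $T$. A change of basis only changes $T$ by a constant factor, which never matters.

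Let $V\subsetneq W$ be modules, and let $q\in W\setminus V$ have least degree. Then $\nabla q\subset V$, so $V+\R q$ is a module. Repeating this step gives a \emph{chain} from $V$ to $W$, which can be made to pass through any intermediate module. If $V$ depends only on $\xi_1,\dots,\xi_k$, then $\partial_jq$ is constant for $j>k$. So a step either adds no variable, or, after a linear change of the remaining coordinates, it adjoins an element
\begin{equation}\label{y}
y_{k+1}=\xi_{k+1}+p_{k+1}(\xi_1,\dots,\xi_k).
\end{equation}
The map $\xi\mapsto y$ preserves measure and has a polynomial inverse, and $|y_j|\lesssim T$ on $\Omega_T(W)$.

The \emph{module of $P$}, denoted $\M$, is spanned by the real and imaginary parts of $P$ and of all its derivatives. We abbreviate $\Omega_T=\Omega_T(\M)$. Identify the complex polynomials of degree at most $\deg P$ with $\R^N$, and let $\Q(\xi)\in\R^N$ be the polynomial $P(\xi+\cdot)$. The components of $\Q$ span $\M$, and $|\Q|\gtrsim1$.

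We use three elementary bounds. Here $c\ne0$ and the definite form $b$ on $\R^2$ are fixed, $a$ is an arbitrary affine function, and $g$ is a real polynomial of bounded degree.
\begin{equation}\label{sub}
\begin{gathered}
|\{t\in\R:|ct^2+a(t)|\le\lambda\}|\lesssim\lambda^{1/2},\qquad |\{\xi\in\R^2:|b(\xi)+a(\xi)|\le\lambda\}|\lesssim\lambda,\\
|\{t\in\R:|g(t)|\le\lambda,\ |g'(t)|\ge\mu\}|\lesssim\lambda/\mu.
\end{gathered}
\end{equation}

\subsection{Estimating the fundamental solution}
We quote \cite[Lemmas 7.3.11 and 7.3.12]{H}. There is a smooth function $\Phi(Q,\zeta)\ge0$ on $(\R^N\setminus0)\times\C^n$, homogeneous of degree $0$ in $Q$ and vanishing for $|\zeta|>1$, with two properties. First, $\int G(\zeta)\Phi(Q,\zeta)\,d\zeta=G(0)$ for every entire $G$, where $d\zeta$ is Lebesgue measure. Second, $|Q(\zeta)|\gtrsim|Q|$ on the support of $\Phi$.

Thus $\Psi(Q,\zeta)=\Phi(Q,\zeta)/Q(\zeta)$ is smooth and homogeneous of degree $-1$ in $Q$. For $u\in C_c^\infty(X)$ and $F=P(D)u$ we have
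\begin{equation}\label{rep}
\widehat u(\xi)=\int\widehat F(\xi+\zeta)\Psi(\Q(\xi),\zeta)\,d\zeta,\qquad\text{hence}\qquad |\widehat u(\xi)|\lesssim\frac{\|F\|_1}{|\Q(\xi)|}.
\end{equation}

For $\omega\in C_c^\infty(\R^N)$ let $m=\omega(\Q/T)$, and let $K$ be the inverse Fourier transform of $m$. We say that $P$ \emph{admits the exponent $a$} if the total variation of $K$ on each fixed ball is $O(T^a\log^2T)$, uniformly for $\omega$ in bounded sets.

\begin{lemma}\label{linear}
If $P$ admits the exponent $1$, then \eqref{apriori} holds. If $P$ admits an exponent $a<1$, then it has a fundamental solution which is a locally finite measure, and which is in $L^1_{loc}$ if $k(\M)=n$.
\end{lemma}
\begin{proof}
Take a dyadic partition $1=\sum_T\psi_T(\Q/T)$, with $\psi_T$ in a bounded subset of $C_c^\infty(\R^N\setminus0)$. Let $K_{T,\zeta}$ correspond to $\omega=\psi_T\Psi(\cdot,\zeta)$. By \eqref{rep},
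\[
\psi_T(\Q(D)/T)u=T^{-1}\int K_{T,\zeta}*(e^{-ix\cdot\zeta}F)\,d\zeta.
\]
If $a=1$, the terms with $T\le2^{Mj}$ contribute $O(j^3)\|F\|_1$ to the $L^1$ norm of $\phi_j*u$ on its support. For a large fixed $M$, the remaining terms have frequencies $|\xi|\ge4^j$. By \eqref{rep} their total contribution to $\phi_j*u$ is bounded pointwise by a constant times
\begin{equation}\label{tail}
\|F\|_1\int_{|\xi|\ge4^j}|\widehat\phi(2^{-j}\xi)|\,d\xi\lesssim\|F\|_1.
\end{equation}
This proves \eqref{apriori}. H\"ormander's fundamental solution \cite[Theorem 7.3.10]{H} is $E=\sum_TT^{-1}\int e^{ix\cdot\zeta}K_{T,\zeta}\,d\zeta$. If $a<1$, the series converges locally in total variation. If $k(\M)=n$, then $\Omega_T$ is bounded and the terms are functions.
\end{proof}

If $k=k(\M)<n$, then $K$ is a kernel on $\R^k$ tensored with a Dirac mass. In the next lemma we therefore regard $\Omega_T$ as a subset of $\R^k$. The case of constant $P$ is trivial and is excluded from now on.

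\begin{lemma}\label{kernel}
\begin{enumerate}
\item[(i)] If the projection of $\Omega_T$ along some direction has measure $O(T^{2a}\log T)$, then $P$ admits the exponent $a$. In particular $P$ always admits $(k-1)/2$.
\item[(ii)] Suppose that $\eta,\eta'$ are independent, $\partial_\eta\M\subset\R$, and $|\partial_{\eta'}\Q|\lesssim T^{1-\lambda}$ on $\Omega_T$. If $|\Omega_T|\lesssim T^v$, then $P$ admits $(v-1-\lambda)/2$.
\item[(iii)] Suppose that the variables are $\xi'\in\R^3$ and possibly one more variable $z$. Suppose that $\M$ is spanned by the coordinates of $\xi'$, by $b(\xi')+h(z)$ with $b$ a nondegenerate quadratic form, and by polynomials in $z$. If $|b|\lesssim T^{3/2}$ on $\Omega_T$ and $|\Omega_T|\lesssim T^v$, then $P$ admits $\frac v2-\frac14$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each part combines Plancherel's theorem with the Cauchy--Schwarz inequality, as in Bernstein's theorem on absolute convergence.

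(i) Let the direction be $e_k$. On each line parallel to $e_k$, the support of $m$ has length $O(T^C)$. The variation of $m$ on the line is $O(1)$, because each component of $\Q$ has boundedly many intervals of monotonicity. By Plancherel in the other variables,
\[
\|K(\cdot,x_k)\|_{L^2(\R^{k-1})}\lesssim T^a(\log T)^{1/2}\min(T^C,|x_k|^{-1}).
\]
Integrate in $x_k$. The last claim follows from $|y_1|,\dots,|y_{k-1}|\lesssim T$.

(ii) The function $(1+T\partial_\eta)(1+T^\lambda\partial_{\eta'})m$ is bounded. So $\lan Tx\cdot\eta\ran\lan T^\lambda x\cdot\eta'\ran K$ has $L^2$ norm $O(T^{v/2})$. The reciprocal of this weight has $L^2$ norm $O(T^{-(1+\lambda)/2})$ on a ball.

(iii) We may assume that $b$ is a sum of squares with signs. Write $m=\omega_1(\xi'/T,(b+h)/T,z)$, where the derivatives of $\omega_1$ in its first four arguments are bounded. Since $|\xi'|\lesssim T$ on the support,
\[
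|b(\nabla_{\xi'})m|\lesssim T^{-2}|b(\xi')|+T^{-1}\lesssim T^{-1/2}.
\]
So $\lan T^{1/2}b(x')\ran K$ has $L^2$ norm $O(T^{v/2})$. Two of the three signs agree, so \eqref{sub} shows that the reciprocal of this weight has $L^2$ norm $O(T^{-1/4})$ on a ball.
\end{proof}

\subsection{A two-sided Duhamel lemma}
The pairing of a forward and a backward Duhamel formula is known from nonlinear dispersive equations \cite{CKSTT}. It exploits the fact that $\widehat F$ vanishes on the characteristic surface. Goldberg \cite{G} obtained $L^p\to L^2$ bounds from such vanishing. Goldberg and Lau \cite[Corollary 1]{GL} proved a frequency localized estimate of the following kind, with the same factor $|s-s'|$ in the kernel.

\begin{lemma}\label{duhamel}
Let $A$ be a real polynomial on $\R^2$ with $\|e^{i\sigma A(D)}\|_{L^1\to L^\infty}\le M/|\sigma|$ for $\sigma\ne0$. Then $\|u\|_2^2\le M\|(D_t+A(D_x))u\|_1^2$ for all $u\in C_c^\infty(\R\times\R^2)$.
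\end{lemma}
\begin{proof}
With $F=(D_t+A(D_x))u$ we have
\[
u(t)=i\int_{s<t}e^{-i(t-s)A(D)}F(s)\,ds=-i\int_{s'>t}e^{-i(t-s')A(D)}F(s')\,ds'.
\]
Pairing the two expressions gives
\[
\|u(t)\|_2^2\le M\iint_{s<t<s'}\frac{\|F(s)\|_1\|F(s')\|_1}{s'-s}\,ds\,ds'.
\]
Integration in $t$ cancels the denominator.
\end{proof}

The hypothesis holds for nondegenerate quadratic forms. It also holds for $\xi_1\xi_2+\kappa\xi_1^3$: integrating first in $\xi_2$ shows that the kernel has modulus $(2\pi|\sigma|)^{-1}$.

\section{Classification of modules in four variables}\label{Class}
In this section $\M$ is any module on $\R^4$ with $k(\M)=4$. If $\M$ contains the square of a nonzero linear form, choose any such form $z$ and put $R=\M\cap\R[z]$. Otherwise put $R=\R$. When $R\neq\R$, we have on $\Omega_T$
\begin{equation}\label{z}
|z|\lesssim T^{1/2},\qquad\text{and}\qquad |h(z)|\lesssim T^{3/2}\ \text{ whenever }h'\in R.
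\end{equation}

\begin{proposition}\label{class}
There are linear coordinates, with $\xi_1=z$ if $R\ne\R$, in which one of the following holds. Here $b$ is a nondegenerate quadratic form, $h$ and $H$ are polynomials, and $\kappa\in\R$.
\begin{enumerate}
\item[(a)] The projection of $\Omega_T$ along $e_4$ has measure $O(T^2\log T)$.
\item[(b)] $\partial_4\M\subset\R$, and $\partial_3\M$ consists of affine functions belonging to $R$.
\item[(c)] $R\ne\R$ and $\M=R+\spn(\xi_2,\xi_3,\xi_4,\,b(\xi_2,\xi_3,\xi_4)+h(z))$.
\item[(d)] $\M=V+\R q$, where $V=R+\spn(\partial_1q,\dots,\partial_4q)$ is a proper submodule, and either
\begin{enumerate}
\item[(d1)] $R=\R$ and $q=\xi_1\xi_4+b(\xi_2,\xi_3)+\kappa\xi_1^3$; or
\item[(d2)] $q=\xi_4+A_0(\xi_2,\xi_3)+h(\xi_1)$, where $A_0$ is a definite form or $\xi_2\xi_3+\kappa\xi_2^3$; or
\item[(d3)] $R=\R$ and $q=\xi_4+\xi_2\xi_3+H(\xi_1,\xi_2)$, where $\partial_1^2H$ is a nonzero constant.
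\end{enumerate}
\end{enumerate}
\end{proposition}

Taylor's formula gives $\Omega_T+[0,1]e_4\subset\Omega_{CT}$. Hence (a) holds whenever $|\Omega_T|\lesssim T^2\log T$.

\subsection{Triangular modules}
Call a module $V$ with $R\subset V\subset\M$ \emph{triangular} if $\dim V-k(V)=\dim R-k(R)$. Equivalently, every step of every chain from $R$ to $V$ adds a variable. Let $k=k(V)$ and regard $V$ as a module on $\R^k$. A chain gives coordinates \eqref{y}, with $y_1=z$ if $R\ne\R$. Then
\[
V_j=R+\spn(y_1,\dots,y_j)
\]
is the set of all elements of $V$ depending only on $\xi_1,\dots,\xi_j$. Any linear form in $V\setminus R$ can be taken as the first element adjoined.

A vector $\eta\in\R^k\setminus0$ is \emph{terminal} for $V$ if $\partial_\eta V\subset\R$. In that case $\{v\in V:\partial_\eta v=0\}$ is a module of codimension one containing $R$, so we can arrange that $\eta=e_k$. Conversely, $e_k$ is terminal if $V\ne R$. If $\eta$ is terminal and $\nabla q\subset V$, then $\partial_\eta q$ is affine.

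\begin{lemma}\label{dich}
Let $V\ne R$ be triangular, and let $q$ be a polynomial on $\R^k$ with $\nabla q\subset V$. Then either $\partial_\eta^2q=0$ for some terminal $\eta$, or $V$ is the sum of $R$ and the linear forms, and in suitable coordinates
\[
q\equiv b(\xi')+h(z)\pmod V
\]
with $b$ definite. Here $\xi'$ denotes the coordinates other than $z$; if $R=\R$, then $\xi'=\xi$ and $h$ is absent.
\end{lemma}
\begin{proof}
Let $N$ be the space of terminal vectors together with $0$. If the first alternative fails, the Hessian of $q$ is definite on $N$. The linear parts of the functions $\partial_\eta q$, $\eta\in N$, lie in $V$, and their restrictions to $N$ give all of $N^*$. Choose coordinates $(\xi'',\xi')$ so that $N=\{\xi''=0\}$ and $\xi'$ is a basis of these linear parts.

Then $q\equiv b(\xi')+q'(\xi'')$ and $V=\spn(\xi')+V'$, where $V'$ is a triangular module in the variables $\xi''$. A terminal vector for $V'$ would be terminal for $V$ and would lie outside $N$. So $V'=R$.
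\end{proof}

We also note the following, for $R\ne\R$ and a linear form $s$ independent of $z$. If $\partial_zH$ and $\partial_s^2H$ belong to $R+\R s$, then integration in $z$ gives
\begin{equation}\label{H}
H(z,s)=h(z)+czs+h_1(s),\qquad h'\in R,\quad \deg h_1\le3.
\end{equation}

\subsection{Case of a triangular $\M$}
Write $q=y_4=\xi_4+A$, where $\nabla A\subset V_3$. Apply Lemma \ref{dich} to $V_3$ and $A$. The second alternative gives (d2), after diagonalizing $b$ if $R=\R$.

In the first alternative take $\eta=e_3$. After subtracting a multiple of $y_3$ from $q$, we have $A=s\xi_3+H(\xi_1,\xi_2)$ with $s\in V_2$ a linear form. If $s\in R$, then (b) holds. Suppose that $s\notin R$.

If $R\ne\R$, then $V_2=R+\R s$ and \eqref{H} applies. We absorb the terms $zs$ and $s^2$ into $\xi_3$ and discard the affine terms, which gives (d2).

If $R=\R$, then $V_2=\spn(1,s,r+h(s))$ in suitable coordinates $(s,r)$. By counting dimensions,
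\[
\M=\spn(1,\,s,\,r+h(s),\,\partial_sA,\,q).
\]
Since $\partial_rH\in V_2$, the derivative $\partial_r^2H$ is constant. If it is not zero we have (d3). If it is zero, then $\partial_rA=cs+c'$. The derivative $\partial_r-c\partial_3$ then maps $\M$ into $\R$, which gives (b).

\subsection{Case of an obstruction in at most three variables}
Suppose from now on that $\M$ is not triangular. The first step of a chain that adds no variable gives an \emph{obstruction} $(V,q)$. This means that $V$ is triangular, $q\in\M\setminus V$, $\nabla q\subset V$, and $q$ depends only on the variables of $V$. We may add elements of $V$ to $q$.

Fix an obstruction for which $k=k(V)$ is least. By the definition of $R$ we have $V\ne R$. We claim that
\begin{equation}\label{gen}
V\text{ is the smallest module containing }R\text{ and the first derivatives of }q.
\end{equation}
Otherwise run a chain through that smaller module. Then $\nabla q\subset V_{k-1}$, so $\partial_kq$ is a constant $c$, and $(V_{k-1},q-cy_k)$ is an obstruction in fewer variables. This proves \eqref{gen}. It follows that
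\begin{equation}\label{nondeg}
\partial_\eta q\text{ is not constant if }\eta\in\R^k\setminus0\text{ and }\partial_\eta R=0.
\end{equation}

Suppose that $k\le3$. We show that $\Omega_T(V+\R q)\subset\R^k$ has measure $O(T^{k-1}\log T)$. Continuing the chain up to $\M$ and using $|y_j|\lesssim T$ for $k<j\le3$ then gives (a).

In the first alternative of Lemma \ref{dich} take $\eta=e_k$. By \eqref{nondeg}, $\ell=\partial_kq$ is a nonconstant affine function in $V_{k-1}$. We may assume that its linear part is a multiple of some $y_i$. For fixed $y_1,\dots,y_{k-1}$, the variable $\xi_k$ lies in an interval of length $O(T/\lan\ell\ran)$. Integration gives the bound.

In the second alternative, if $\xi'$ has at least two components, the bound follows from \eqref{sub}. If it has one component, then $R\ne\R$, since otherwise $\M$ would contain a square. So $k=2$, and \eqref{sub} and \eqref{z} give the bound $T^{1/2}\cdot T^{1/2}$.

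\subsection{Case of an obstruction in four variables}
\begin{lemma}\label{four}
Suppose that $k=4$ and that (a) fails. Then, modulo $V$ and in suitable coordinates, one of the following holds, with $b$ nondegenerate.
\begin{enumerate}
\item[(S1)] $V$ is the sum of $R$ and the linear forms, and $q=b(\xi')+h(z)$, in the notation of Lemma \ref{dich}.
\item[(S2)] $R=\R$ and $q=\xi_1\xi_4+b(\xi_2,\xi_3)+\kappa\xi_1^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{dich} we may assume that $\partial_4^2q=0$. After subtracting a multiple of $y_4$,
\[
q=s\xi_4+p,
\]
where $s\in V_3$ is a linear form, nonzero by \eqref{nondeg}, and $p$ is independent of $\xi_4$. Run the chain for $V_3$ through $R+\R s$. We obtain coordinates $(s,r,\xi_3)$, with $V_2$ depending on $(s,r)$. There are two possibilities. Either \emph{$s$ comes first}, which means that $R=\R$ or (after scaling) $s=z$. Or $r=z$ and $V_2=R+\R s$.

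The functions $\partial_rp$ and $\partial_3p$, and all second derivatives of $p$, lie in $V_3$. Since $\partial_3V_3\subset\R$, it follows that
\[
w:=\partial_3p=c_3\xi_3+c_2r+c_1s^2+(\text{an affine function of }s).
\]

Let $\Pi$ be the projection of $\Omega_T$ along $e_4$. Call a part of $\Pi$ \emph{small} if it has measure $O(T^2\log T)$. By assumption $\Pi$ is not small. On $\Pi$ we have $|s|+|w|\lesssim T$. For fixed $s$ the variable $r$ lies in an interval of length $O(T)$, and so does $\xi_3$ for fixed $(s,r)$. Moreover
\begin{equation}\label{g}
g:=q-s\,\partial_sq=p-s\,\partial_sp\quad\text{satisfies}\quad|g|\lesssim T\lan s\ran\ \text{ on }\Pi.
\end{equation}
We have $\partial_3g=-2c_1s^2+O(T)$ on $\Pi$. Let $C_0$ be a large constant. If $c_1\ne0$ and $|s|\ge C_0T^{1/2}$, then \eqref{sub} confines $\xi_3$ to a set of measure $O(T/|s|)$. Therefore
\begin{equation}\label{star}
\text{if }c_1\ne0,\text{ the part of }\Pi\text{ where }|s|\ge C_0T^{1/2}\text{ is small.}
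\end{equation}

\emph{Case 1: $c_2=c_3=0$.} Applying \eqref{nondeg} to a combination of $e_3$ and $e_4$ shows that $c_1\ne0$. Now $\partial_3g$ equals $-c_1s^2$ plus a constant. So $\xi_3$ lies in an interval of length $O(T/\lan s\ran)$, and $\Pi$ is small. This case does not occur.

\emph{Case 2: $c_3=0$, $c_2\ne0$.} Here $g$ is affine in $\xi_3$, with slope $c_2r$ plus a function of $s$. For fixed $s$, the section of $\Pi$ therefore has area $O(T\lan s\ran\log T)$. So the part where $|s|\lesssim T^{1/2}$ is small. By \eqref{z} and \eqref{star}, $s$ is not $z$, and $c_1=0$.

After subtracting a multiple of $y_3$,
\[
q=s\xi_4+w\xi_3+H(s,r),
\]
where $s$ and $w$ are independent linear forms in $(s,r)$. By \eqref{gen}, every nonzero $\eta\in\spn(e_3,e_4)$ is terminal for $V$, and $\partial_\eta^2q=0$. A linear change of $(\xi_3,\xi_4)$ thus lets any nonzero linear form in $(s,r)$ play the role of $s$, and we remain in Case 2. If $R\ne\R$ we could choose $z$, which was just excluded.

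So $R=\R$ and $V_2=\spn(1,s,w)$. The second derivatives of $H$ lie in $V_2$, hence $\deg H\le3$. Let $H_3$ be the cubic part of $H$. If $H_3$ has a repeated factor, choose that factor as $s$. Then take $r=w$. If $H_3=\kappa s^3$, we absorb the quadratic part of $H$ into $\xi_3$ and $\xi_4$ and obtain (S2).

Otherwise put $\rho=|(s,r)|\lesssim T$. Since $q-s\partial_sq-r\partial_rq=-2H_3+O(\lan\rho\ran^2)$, we have $|H_3|\lesssim T\lan\rho\ran$ on $\Pi$. Consider the part where $|s|\ge C_0T^{1/2}$. Outside narrow cones around the simple real zero lines of $H_3$ we have $|H_3|\gtrsim\rho s^2$, so this part has no points there. Inside the cones, $(s,r)$ lies within $O(T/\rho)$ of a zero line. Each dyadic range of $\rho$ thus contributes area $O(T)$ in $(s,r)$. So $\Pi$ is small, a contradiction.

\emph{Case 3: $c_3\ne0$ and $s$ comes first.} Now $V_3=V_1+\spn(y_2,w)$. So every direction in the $(r,\xi_3)$-plane is terminal for $V_3$ and may serve as $e_3$. Hence
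\[
p=b(r,\xi_3)+rh_1(s)+\xi_3h_2(s)+h(s),\qquad \deg h_1,\deg h_2\le2,
\]
for a quadratic form $b$. If $b$ is not definite, we take $e_3$ to be a zero of $b$ and return to Case 1 or 2.

If $b$ is definite, then by \eqref{sub} and \eqref{g} the section of $\Pi$ at fixed $s$ has area $O(T\lan s\ran)$. So the part where $|s|\lesssim T^{1/2}$ is small. By \eqref{z} and \eqref{star}, $R=\R$ and both $h_1$ and $h_2$ are affine. Then $h''=\partial_s^2p\in V_1$ is affine. Absorbing the quadratic terms divisible by $s$ into $\xi_4$ gives (S2).

\emph{Case 4: $c_3\ne0$ and $r=z$.} For fixed $(s,z)$, the variable $\xi_3$ lies in a set of measure $O((T\lan s\ran)^{1/2})$. By \eqref{z}, the part where $|s|\lesssim T^{2/3}$ is small. By \eqref{star}, $c_1=0$.

Take the linear part of $w$ as the new coordinate $\xi_3$. Then $\xi_3\in V$ and $p=c\xi_3^2+c'\xi_3+H(z,s)$, with $c\ne0$ and $H$ as in \eqref{H}. If $\deg h_1=3$, then \eqref{g} and \eqref{z} give $|s|^3\lesssim T^2$ on $\Pi$, so $\Pi$ is small. Therefore $\deg h_1\le2$. Absorbing the terms $zs$ and $s^2$ into $\xi_4$ and using \eqref{gen}, we obtain (S1).
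\end{proof}

We now finish the proof of Proposition \ref{class}. Assume that $k=4$ and that (a) fails. We claim that $\M=V+\R q$.

If not, the next step of a chain gives $q_2\in\M\setminus(V+\R q)$ and a linear form $\lambda$ with $\partial_\eta q_2-\lambda(\eta)q\in V$ for all $\eta$. Suppose that $\lambda\ne0$. Equality of mixed derivatives shows that, for $\eta\in\ker\lambda$, the function $\partial_\eta q$ is a sum of derivatives of elements of $V$. In (S1) and (S2) such derivatives depend only on $\xi_1$. But $b$ is nondegenerate, so the vectors $\eta$ for which $\partial_\eta q$ depends only on $\xi_1$ span at most a line. Hence $\lambda=0$.

Every nontrivial combination of $q$ and $q_2$ therefore forms an obstruction with $V$, and Lemma \ref{four} applies to it. There are three possibilities.
\begin{itemize}
\item $R\ne\R$. All combinations have nondegenerate Hessian on the three dimensional space $\ker z$. This is impossible, because the determinant is a real cubic form in the two coefficients.
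\item $R=\R$ and $V$ contains a nonaffine function. All combinations are of type (S2) with $\kappa\ne0$. The form $\xi_1$ is determined up to a factor by $V=\spn(1,\xi_1,\xi_2,\xi_3,\xi_4+3\kappa\xi_1^2)$. So some combination has no cubic part, a contradiction.
\item $V$ is the space of affine functions. We may take $q$ and $q_2$ to be quadratic forms. All their combinations are nondegenerate, so their gradients are independent at each $\xi\ne0$. By homogeneity, the part of $\Omega_T$ where $|\xi|\sim\rho$ has measure $O(\rho^4(T/\rho^2)^2)=O(T^2)$. Summing over dyadic $1\le\rho\lesssim T$ gives (a), a contradiction.
\end{itemize}

So $\M=V+\R q$. Type (S2) gives (d1). Type (S1) gives (c) if $R\ne\R$. If $R=\R$, then $b$ is not definite, since that would give $|\Omega_T|\lesssim T^2$. So it gives (d1) with $\kappa=0$. \qed

\section{Proof of Theorems \ref{main} and \ref{holder}}\label{Mainproof}
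\subsection{Proof of Theorem \ref{main}}
Let $\M$ be the module of $P$. If $k(\M)\le3$, Lemmas \ref{kernel}(i) and \ref{linear} give \eqref{apriori}. So let $n=k(\M)=4$ and apply Proposition \ref{class}.

\subsubsection{Cases (a), (b) and (c)}
By Lemma \ref{linear} it is enough to check that $P$ admits the exponent $1$. In case (a) this is Lemma \ref{kernel}(i). In case (b) apply Lemma \ref{kernel}(ii) with $\eta=e_4$ and $\eta'=e_3$. We can take $(v,\lambda)=(4,1)$ if $R=\R$, and $(v,\lambda)=(\frac72,\frac12)$ otherwise, by \eqref{z}.

In case (c), \eqref{z} gives $|b|\lesssim T^{3/2}$ on $\Omega_T$. Since $b$ is definite on some plane, \eqref{sub} shows that each section of $\Omega_T$ at fixed $z$ has measure $O(T^2)$. So Lemma \ref{kernel}(iii) applies with $v=\frac52$.

\subsubsection{Normal forms in case (d)}\label{normal}
Since $P$ generates $\M$, we have $P=c(q+v)$ with $c\ne0$ and $v$ in the complex span $V^\C$. Take a chain $R=W_0\subset\dots\subset W_l=V$, and suppose that $v\in W_i^\C$ with $i\ge1$. Choose $\zeta\in\C^4$ with $\zeta\cdot\nabla q+v\in R^\C$. Differentiation maps $W_i$ into $W_{i-1}$, so Taylor's formula gives $P(\cdot+\zeta)=c(q+v')$ with $v'\in W_{i-1}^\C$. By induction, we may replace $P$ by an equivalent polynomial and assume that
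\[
P-q\in R^\C.
\]

\subsubsection{Case (d1)}
Here $P=\xi_1\xi_4+b(\xi_2,\xi_3)+\kappa\xi_1^3+c_0$ with $c_0\in\C$. Let $F=P(D)u$ and $w=\phi_j*u$. A subscript $\lambda$ denotes the Fourier transform in $x_1$ at $\xi_1=\lambda$. Then
\[
\big(D_4+\lambda^{-1}b(D_2,D_3)+\gamma\big)w_\lambda=\lambda^{-1}(\phi_j*F)_\lambda,\qquad\gamma=\kappa\lambda^2+c_0/\lambda.
\]
The support of $w$ lies in a fixed ball, so $\|w_\lambda\|_2\lesssim\|w\|_2$ for all $\lambda$. For a small fixed $\delta>0$, the frequencies $|\lambda|<\delta$ therefore carry at most half of $\|w\|_2^2$.

For $|\lambda|\ge\delta$ we have $|e^{i\gamma x_4}|\sim1$ on the support. Lemma \ref{duhamel}, applied to $e^{i\gamma x_4}w_\lambda$ with $M\sim|\lambda|$, gives
\[
\|w_\lambda\|_2^2\lesssim|\lambda|^{-1}\|(\phi_j*F)_\lambda\|_1^2\lesssim|\lambda|^{-1}\lan2^{-j}\lambda\ran^{-2}\|F\|_1^2.
\]
Integrating in $\lambda$, we obtain $\|w\|_1\lesssim\|w\|_2\lesssim j^{1/2}\|F\|_1$.

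\subsubsection{Cases (d2) and (d3)}
In case (d2), $P=\xi_4+A_0(\xi_2,\xi_3)+h(\xi_1)$, where $h$ is now a complex polynomial of degree $\nu\ge1$.

Suppose first that the leading coefficient of $h$ is not real. For the module of this normalized $P$ we have $|\xi_1|\lesssim T^{1/\nu}$ and $|\partial_1\Q|\lesssim T^{1-1/\nu}$ on $\Omega_T$, and $|\Omega_T|\lesssim T^{3+1/\nu}$. Lemma \ref{kernel}(ii), with $\eta=e_4$ and $\eta'=e_1$, gives the exponent $1$.

If the leading coefficient is real, then $\nu\ge2$, because $k(\M)=4$. An imaginary translation of $\xi_1$ makes the next coefficient real as well, so that $\deg\operatorname{Im}h\le\nu-2$. In case (d3), a translation of $\xi_4$ gives $P=q$.

Write $t=x_4$ and $\tau=\xi_4$, and let $x,\xi\in\R^3$ denote the other variables. In both remaining cases
\[
P=\tau+S(\xi),\qquad S=A(\xi)+iB(\xi_1),
\]
with $A$ and $B$ real, and for some $\delta\in(0,1]$
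\begin{equation}\label{hyp}
|\partial^\gamma A|\lesssim\lan\nabla A\ran\ \ (|\gamma|\ge1),\qquad
|\partial^\gamma B|\lesssim\lan\nabla A\ran^{1-\delta}\ \ (|\gamma|\ge0),\qquad
|\{|\nabla A|\le T\}|\lesssim T^3.
\end{equation}
In (d2) this follows by inspection, with $\delta=1/(\nu-1)$. In (d3), $B=0$ and $\spn(1,\partial_1A,\partial_2A,\partial_3A)$ is a module in three variables, which gives \eqref{hyp}.

Fix $0<\epsilon<\delta$ and a real $\psi\in C_c^\infty(\R^3\setminus0)$. Put $m_T=\psi(\nabla A/T)$ and $\ell=T^{\epsilon-1}$. We will show that, for large $T$ and for smooth $u$ supported in a fixed ball,
\begin{equation}\label{piece}
\|m_T(D_x)u\|_{L^1_tL^2_x}\lesssim T^{\epsilon/2}\|P(D)u\|_1+T^{-1}\|u\|_1.
\end{equation}

For $|\theta|\le2\ell$ let
\[
G_{\sigma,\theta}(x)=\int e^{i(x\cdot\xi-\sigma A(\xi))}m_T(\xi)^2e^{\theta B(\xi_1)}\,d\xi.
\]
By \eqref{hyp}, the amplitude and all its derivatives are bounded. We claim that
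\begin{align}
|G_{\sigma,\theta}(x)|&\lesssim T/|\sigma|&&\text{for all }x\text{ and all }\sigma\ne0,\label{G1}\\
|G_{\sigma,\theta}(x)|&\lesssim T^{-2}&&\text{for }|x|\lesssim1,\quad\ell\le|\sigma|\le2\ell.\label{G2}
\end{align}

In \eqref{G2} the gradient of the phase has size comparable to $T^\epsilon$, and its higher derivatives are $O(T^\epsilon)$. Integration by parts gives $O(T^{3-J\epsilon})$ for every $J$.

For \eqref{G1}, suppose first that $A_0$ is definite. For fixed $\xi_1$ the amplitude is a bump at scale $T$ in $(\xi_2,\xi_3)$, so its inverse Fourier transform has bounded $L^1$ norm. The two dimensional dispersive estimate bounds the integral in $(\xi_2,\xi_3)$ by $C/|\sigma|$, and $|\xi_1|\lesssim T$.

In all other cases $A=\xi_2\xi_3+H(\xi_1,\xi_2)$. The amplitude is a bump at scale $T$ in $\xi_3$, so the integral in $\xi_3$ is $O(T\lan T(x_3-\sigma\xi_2)\ran^{-2})$. For fixed $\xi_2$, the condition $|\partial_1H|\lesssim T$ confines $\xi_1$ to a set of measure $O(T)$. Integration in $\xi_1$ and then in $\xi_2$ gives \eqref{G1}.

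Let $F=P(D)u$ and $v=m_T(D)u(t)$. Duhamel's formula on $[t-\ell,t]$ and on $[t,t+\ell]$ gives $v=v_++r_+=v_-+r_-$, where
\[
v_\pm=i\int_0^{\pm\ell}(m_Te^{-i\sigma S})(D)F(t-\sigma)\,d\sigma,\qquad r_\pm=(m_Te^{\mp i\ell S})(D)u(t\mp\ell).
\]
Expanding $\lan v-r_+,v-r_-\ran$ in $L^2_x$, we find
\[
\|v\|_2^2=\lan v_+,v_-\ran+\lan r_+,v\ran+\lan v,r_-\ran-\lan r_+,r_-\ran.
\]
The pairing of $(m_Te^{-i\sigma_1S})(D)g_1$ with $(m_Te^{-i\sigma_2S})(D)g_2$ is a constant times $\lan G_{\sigma_1-\sigma_2,\sigma_1+\sigma_2}*g_1,g_2\ran$. In the last three terms $|\sigma_1-\sigma_2|$ is $\ell$ or $2\ell$, and $g_1,g_2$ are supported in a fixed ball, so \eqref{G2} applies. We use \eqref{G1} for the first term. This gives
\[
\|v\|_2\lesssim Y(t)^{1/2}+T^{-1}\sum_{i=-1}^{1}\|u(t+i\ell)\|_1,\qquad
Y(t)=T\iint_{t-\ell<s<t<s'<t+\ell}\frac{\|F(s)\|_1\|F(s')\|_1}{s'-s}\,ds\,ds'.
\]

Let $I$ be an interval of length $\ell$. As in Lemma \ref{duhamel}, integration in $t$ gives $\int_IY\le T(\int_{3I}\|F(s)\|_1ds)^2$. By Cauchy--Schwarz,
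\[
\int_IY^{1/2}\,dt\le(\ell T)^{1/2}\int_{3I}\|F(s)\|_1\,ds.
\]
Summing over a partition of $\R$ into such intervals proves \eqref{piece}.

Finally let $w=\phi_j*u$, so that $\|P(D)w\|_1\lesssim\|F\|_1$. Decompose $w$ by a dyadic partition of unity in $|\nabla A|$, and estimate each part in $L^1$ on the support of $w$. By \eqref{rep}, $|\widehat w|\lesssim\|F\|_1\lan\tau+A\ran^{-1}$. So the part with $|\nabla A|\lesssim T_0$ has $L^2$ norm at most $C(T_0)\|F\|_1$. The part with $|\nabla A|\gtrsim2^{Mj}$ is bounded by \eqref{tail}, for an $M$ depending only on $A$. We apply \eqref{piece} to $w$ for the remaining values of $T$, and obtain
\[
\|w\|_1\le C(T_0)2^{Mj\epsilon/2}\|F\|_1+CT_0^{-1}\|w\|_1.
\]
For large $T_0$ the last term can be absorbed. Since $\epsilon$ is arbitrarily small, Theorem \ref{main} follows. \qed

\subsection{Duality (Proof of Theorem \ref{holder})}\label{dual}
Fix an even $\phi$ supported in the unit ball with $\int\phi=1$. Let $M_j$ be the best constant in $\|\phi_j*v\|_1\le M_j\|P(-D)v\|_1$ for $v\in C_c^\infty(X)$. By Theorem \ref{main}, $M_j\lesssim2^{j\varepsilon}$ for every $\varepsilon>0$.

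For $g\in L^\infty$, the functional $P(-D)v\mapsto\int(\phi_j*g)v$ has norm at most $M_j\|g\|_\infty$ on a subspace of $L^1$. By the Hahn--Banach theorem there is a $w$ with
\begin{equation}\label{HB}
P(D)w=\phi_j*g\ \text{ in }X,\qquad\|w\|_\infty\le M_j\|g\|_\infty.
\end{equation}

Let $f\in C^\alpha$ have compact support. Put $g_j=(\phi_j-\phi_{j-1})*f$, so that $\|g_j\|_\infty\lesssim2^{-j\alpha}$. Telescoping the sequence $\phi_j*\phi_j*\phi_j*f$ gives
\[
f=\phi_1*\phi_1*\phi_1*f+\sum_{j\ge2}(\phi_j*\phi_j+\phi_j*\phi_{j-1}+\phi_{j-1}*\phi_{j-1})*g_j.
\]
Each term has the form $\phi_i*\phi_{i'}*g$. We solve \eqref{HB} with right side $\phi_{i'}*g$ and convolve the solution with $\phi_i$. For the terms with index $j$ the result has $C^\beta$ norm $O(2^{j(\beta+\varepsilon-\alpha)})$. So the sum converges in $C^\beta$ for every $\beta<\alpha$. It solves $P(D)u=f$ at the points of $X$ at distance more than $1$ from the boundary.

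Now let $f\in C^\alpha_{loc}$. For each $l\ge1$ we have a solution $u_l$ on $\{|x|<l+2\}$ with the stated regularity. Choose $\beta_l\uparrow\alpha$. The difference $u_{l+1}-u_l$ solves the homogeneous equation. Its mollifications converge to it in $C^{\beta_l}(\{|x|\le l\})$.

By Malgrange's approximation theorem \cite[Theorem 7.3.6]{H}, every smooth solution of the homogeneous equation on an open ball is a $C^\infty$ limit there of exponential polynomial solutions. Subtracting such a solution from $u_{l+1}$, we arrange inductively that $\|u_{l+1}-u_l\|_{C^{\beta_l}(|x|\le l)}\le2^{-l}$. The limit of the $u_l$ is the required solution. \qed

\section{Proof of Theorem \ref{three}}\label{Three}
Let $\M$ be the module of $P$. If $k(\M)\le2$, then $P$ admits the exponent $\frac12$ by Lemma \ref{kernel}(i).

Let $n=k(\M)=3$. Introduce a new variable $z$, and apply Proposition \ref{class} to $\M^*=\M+\spn(z,z^2)$, with $R=\spn(1,z,z^2)$. The vectors $e_2,e_3,e_4$ lie in the hyperplane $z=0$, and the restriction of $\M^*$ to that hyperplane is $\M$. Also $\Omega_T(\M^*)=[-T^{1/2},T^{1/2}]\times\Omega_T(\M)$. Since $R\neq\R$, there are four cases.
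\begin{itemize}
\item In case (a), a projection of $\Omega_T(\M)$ has area $O(T^{3/2}\log T)$. So $P$ admits $\frac34$.
\item In case (b), two independent derivatives map $\M$ into $\M\cap\R[z]=\R$. Lemma \ref{kernel}(ii) with $(v,\lambda)=(3,1)$ gives the exponent $\frac12$.
\item In case (c), $\M$ is spanned by the affine functions and $b$. Lemma \ref{kernel}(iii) with $v=2$ gives the exponent $\frac34$.
\item In case (d2), $\M$ is spanned by $q=\xi_4+A_0(\xi_2,\xi_3)$ and its first derivatives. By the argument of Section \ref{normal}, $P$ is equivalent to $q$, and hence to one of \eqref{except}.
\end{itemize}

Outside the last case, Lemma \ref{linear} gives a fundamental solution $E$ with the stated properties. Then $E*f$ is continuous for $f\in C_c(\R^n)$.

In the last case, Lemma \ref{duhamel} gives $\|v\|_1\lesssim\|v\|_2\lesssim\|P(-D)v\|_1$ for $v\in C_c^\infty(X)$. By Hahn--Banach, for each bounded $g$ the equation $P(D)w=g$ has a solution in $X$ with $\|w\|_\infty\lesssim\|g\|_\infty$. Given $f\in C_c(\R^3)$, put $g_0=f$ and $g_{l+1}=g_l-\phi_{j_l}*g_l$, where $j_l$ is so large that $\|g_{l+1}\|_\infty\le2^{-l}$. Let $w_l$ be the solution for $g_l$. Then $\sum_l\phi_{j_l}*w_l$ converges uniformly, and it solves $P(D)u=f$ on a ball whose radius is smaller by $1$.

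So in every case there is a continuous solution on each ball. The approximation argument of Section \ref{dual}, in the uniform norm, gives one on $\R^n$. \qed

\section{Five or more variables (Proof of Theorem \ref{counter})}\label{Five}
The variable $s$ supplies a damping term for the Schr\"odinger equation in $(t,x)$. A wave from a point source can then spread out and die away inside a small ball, so that compact support costs almost nothing.

Let $d=n-2$ and $L=\partial_t+i\partial_s-i\Delta_x$. The operator in Theorem \ref{counter} is the transpose of $-L$. Fix nonzero functions $\psi\in C_c^\infty((1,2))$ and $\widehat g\in C_c^\infty(\R^d)$, and a small $\epsilon>0$. For large $N$ put $M=N^{1+2\epsilon}$, $g_N=N^dg(N\cdot)$, and
\[
w(t,s)=\int e^{-\sigma(t+is)}\psi(\sigma/M)\,d\sigma,\qquad v=\mathbf 1_{t>0}\,w(t,s)\,e^{it\Delta}g_N(x).
\]
Since $(\partial_t+i\partial_s)w=0$, we have $Lv=\delta(t)w(0,s)g_N(x)$. This is a measure of total variation $O(1)$.

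For every $J$ and all $t\ge0$ we have $|w|\lesssim Me^{-Mt}\lan Ms\ran^{-J}$. So $w=O(N^{-J})$ for every $J$, unless $t$ and $|s|$ are at most $N^{-1-3\epsilon/2}$. For such $t$, integration by parts shows that $e^{it\Delta}g_N$ and its gradient are $O(N^{-J})$ when $|x|\ge\frac12N^{-\epsilon}$. Hence $v$ and $\nabla_xv$ are $O(N^{-J})$ outside the ball of radius $N^{-\epsilon}$ about the origin.

Multiply $v$ by a cutoff at scale $N^{-\epsilon}$ which equals $1$ on that ball, and mollify at a very small scale. We obtain functions $v_N\in C_c^\infty(\R^n)$ whose supports shrink to the origin, with
\begin{equation}\label{Lv}
\|Lv_N\|_1\lesssim1.
\end{equation}

Let $\chi\ge0$ be a nonzero function in $C_c^\infty((1,2))$, and put $h=\chi(Mt)\overline v$. By Plancherel's theorem in $(s,x)$, we have $\int hv\sim N^d$. The cutoff changes this integral by $O(N^{-J})$. So $|\int hv_N|\gtrsim N^d$ if the mollification is fine enough.

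The dispersive estimate at $t\sim1/M$ gives $\|h\|_\infty\lesssim M^{1+d/2}$ and $\|\nabla h\|_\infty\lesssim N^2M^{1+d/2}$. Hence $\|h\|_{C^\alpha}\lesssim N^{2\alpha}M^{1+d/2}$. The norm of $v_N$ as a functional on $C^\alpha(\R^n)$ is therefore at least
\[
cN^{\frac d2-1-2\alpha-(d+2)\epsilon}.
\]
Since $\alpha<\frac{d-2}4$, this tends to infinity if $\epsilon$ is small.

By the uniform boundedness principle, there is an $f\in C^\alpha(\R^n)$ for which the sequence $\int fv_N$ is unbounded. If $u$ were a bounded solution near the origin, then for large $N$ we would have $|\int fv_N|=|\int u\,Lv_N|\lesssim1$ by \eqref{Lv}. This is a contradiction. \qed

\end{document}
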